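\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\bK}{\mathbf K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Sieg}{\mathfrak S}
\newcommand{\Lap}{\mathcal D}
\newcommand{\mass}{\mathsf m}
\newcommand{\HS}{\mathrm{HS}}
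\newcommand{\disc}{\mathrm{disc}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Limit multiplicities for congruence subgroups]{Limit multiplicities for congruence subgroups of arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F72, 22E55}
\keywords{Limit multiplicities, congruence subgroups, residual spectrum, Eisenstein series, Hecke operators}

\begin{abstract}
Let $G$ be a connected reductive group over a number field. Along every non-degenerate family of congruence subgroups of a fixed arithmetic group, the full discrete spectrum becomes equidistributed with respect to the Plancherel measure. This was known under the hypothesis (TWN) on global normalizing factors, which is open in general. Our proof does not use that hypothesis. For simple simply connected groups we obtain an error term that saves a power of the covolume. We also bound the residual spectrum with coefficients in any irreducible congruence representation by a power less than one of its dimension.
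\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a connected reductive group over a number field $F$, with center $Z_G$, and put $[G]=G(F)\backslash G(\A_F)^1$. Fix a finite set $S$ of places containing the archimedean ones and a compact open subgroup $K_0$ of $G(\A_F^S)$. An open subgroup $K\subset K_0$ defines the measure
\[
\mu_K=\frac{\vol K}{\vol[G]}\sum_\pi\dim\Hom\bigl(\pi,L^2([G])^K\bigr)\,\delta_\pi
\]
on the unitary dual of $G(F_S)^1$. For $h\in C_c^\infty(G(F_S)^1)$ write $\hat h(\pi)=\tr\pi(h)$. Following Finis--Lapid \cite{FL18b}, a family of such subgroups is \emph{non-degenerate} if $\vol(K\cap H(\A_F^S)^+)\to0$ for every $F$-simple normal subgroup $H$ of $G$. Here the plus sign denotes the image of the simply connected cover. We prove the following theorem.

\begin{theorem}[Limit multiplicities]\label{thm:main}
Along every non-degenerate family of open subgroups of $K_0$, and for every $h\in C_c^\infty(G(F_S)^1)$,
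\[
\mu_K(\hat h)-\sum_{z\in Z_G(F)\cap K}h(z)\longrightarrow0.
\]
Consequently every such family has the limit multiplicity property.
\end{theorem}

The second assertion follows from the first by Sauvageot's density principle \cite{Sau97}, in the form of \cite[Theorem~2.1]{FL18b}. When $Z_G(F)\cap K=1$, it says that $\mu_K(A)$ tends to the Plancherel measure of $A$ for every Jordan measurable subset $A$ of the tempered dual, and to zero for every bounded set $A$ of non-tempered representations. No condition is imposed on the type of $G$, on its rank, or on the shape of the subgroups $K$.

The problem goes back to DeGeorge--Wallach \cite{DW78}. For cocompact lattices, see Delorme \cite{Del86} and Abert et al.\ \cite{ABB17}. For non-compact quotients, Rohlfs--Speh \cite{RS87} and Savin \cite{Sav89} treated the discrete series in normal towers. Finis--Lapid--M\"uller \cite{FLM15} treated the whole dual for principal congruence subgroups, assuming two properties of intertwining operators, (BD) and (TWN), which they verified for $\GL_n$ and $\SL_n$. Under the same assumptions, Theorem~\ref{thm:main} is \cite[Theorem~1.4]{FL18b}. Glazer--Lapid--Mao--Shusterman \cite[Corollary~1.6]{GLMS26} recently deduced (BD) for every group from their linear support bound for supercuspidal matrix coefficients. This left (TWN) as the only hypothesis.

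Property (TWN) bounds the winding numbers of the global normalizing factors. It was proved in \cite{FL17} for inner forms of $\GL_n$ and $\SL_n$, for quasi-split classical groups, and for $G_2$. The proofs use functional equations of automorphic $L$-functions and bounds for their numbers of poles. Neither is available for a general group. We use (BD), and we replace (TWN) by arguments with Hecke operators and with open subgroups of $p$-adic groups.

The convergence is quantitative for simple groups. Suppose that $G$ is simply connected, $\Q$-simple, and isotropic over $\Q$, which includes restrictions of scalars. Fix an integral model as in Section~\ref{sec:prelim}. Let $R_{\Gamma,\disc}$ and $R_{\Gamma,\cusp}$ be the discrete and cuspidal parts of $L^2(\Gamma\backslash G(\R))$.

\begin{theorem}[A power saving]\label{thm:power}
There is $\delta>0$ such that for every $h\in C_c^\infty(G(\R))$ and every congruence subgroup $\Gamma\subset G(\Z)$,
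\[
\frac{\tr R_{\Gamma,\disc}(h)}{\vol(\Gamma\backslash G(\R))}=\sum_{z\in Z_G\cap\Gamma}h(z)+O_h\bigl([G(\Z):\Gamma]^{-\delta}\bigr).
\]
The same holds for $R_{\Gamma,\cusp}$.
\end{theorem}

The congruence subgroup property \cite{Mat69} gives the following consequence, which covers the types $F_4$, $E_6$, $E_7$, and $E_8$.

\begin{corollary}[Subgroups of finite index]
Let $G$ be a simply connected simple Chevalley group of rank at least two. The family of all subgroups of finite index in $G(\Z)$ has the limit multiplicity property.
\end{corollary}

These results rest on two bounds for the non-cuspidal spectrum. Keep $G$ as in Theorem~\ref{thm:power}, let $r$ be its $\Q$-rank, and put $\bK_f=G(\widehat\Z)$. For a finite-dimensional unitary representation $\tau$ of $\bK_f$ and a representation $\mathcal V$ of $G(\A)$, write $\mathcal V(\tau)=(\mathcal V\otimes\tau)^{\bK_f}$. We apply this to the summands of
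\[
L^2=L^2([G])=L^2_{\cusp}\oplus L^2_{\res}\oplus L^2_{\cont}.
\]
Let $\Lap=1-\sum Z_i^2$, where $(Z_i)$ is an orthonormal basis of $\Lie G(\R)$ for the Cartan inner product. For $Y\ge2$, let $\Pi_Y$ be the spectral projection of $\Lap$ for the interval $[1,Y^2]$. For a $\bK_f$-invariant set $E\subset[G]$ and a closed subspace $\mathcal V\subset L^2(\tau)$ stable under $\Pi_Y$, put
\[
\mass_Y(E,\mathcal V)=\norm{1_E\,\Pi_Y|_{\mathcal V}}_{\HS}^2 .
\]
In particular $\mass_Y([G],\mathcal V)=\dim\Pi_Y\mathcal V$. Let $\Omega_T\subset[G]$ be the compact set obtained by cutting off the cusps at logarithmic height $T\ge1$.

\begin{theorem}[The residual spectrum]\label{thm:res}
There are $C,\delta>0$ such that for every irreducible representation $\tau$ of $\bK_f$,
\[
\dim\Pi_YL^2_{\res}(\tau)\ll Y^C(\dim\tau)^{1-\delta}.
\]
\end{theorem}

For fixed $\tau$, polynomial growth in $Y$ is M\"uller's trace class theorem \cite{Mul89,Mul98}. The new information is the dependence on $\tau$.

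\begin{theorem}[The continuous spectrum]\label{thm:cont}
There are $C,\delta>0$ such that for every open subgroup $K\subset\bK_f$, with $\tau=\Ind_K^{\bK_f}1$,
\[
\mass_Y\bigl(\Omega_T,L^2_{\cont}(\tau)\bigr)\ll Y^CT^r[\bK_f:K]^{1-\delta}.
\]
\end{theorem}

The proofs have three components. The first is an amplifier. At a split prime, the Satake parameter of a residual representation is non-tempered. The parameter of a unitary Eisenstein series satisfies an equation determined by the central character of the inducing datum. Both conditions have Plancherel measure zero. A sum of Hecke operators over many primes therefore shows that these parts of the spectrum have little mass on $\Omega_T$, provided that the central character is fixed. The use of Hecke operators to remove Eisenstein series is due to Lindenstrauss--Venkatesh \cite{LV07} and was made quantitative by Finis--Lapid \cite{FL21}, in both cases for the Weyl law.

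A residual form may decay very slowly and have almost all its mass outside $\Omega_T$, so this does not yet count such forms. The second component deals with this. Square integrability gives a recurrence for each constant term in which every term is shifted toward the compact part of $[G]$. We use it to construct a weighted norm on the residual spectrum, and an operator whose eigenvalues have modulus at least one but which is a contraction up to a small Hilbert--Schmidt error. This bounds the dimension. The argument is in the spirit of Lasota--Yorke inequalities \cite{LY73} and of the Lax--Phillips semigroup \cite{LP76}.

The third component deals with the central characters. Their number at level $K$ can be a power of the level larger than the saving from the amplifier. For each cusp we degenerate $K$ to a subgroup normalized by a one-parameter central torus of the Levi subgroup, and at that level the characters can be separated. For example, $\Gamma_0(p^{2m})\subset\SL_2(\Z)$ degenerates at the cusp $1/p^m$ to $\Gamma_1(p^m)$. The sum of the indices of these subgroups is essentially at most the index of $K$, because the canonical volume of a $p$-adic flag variety is bounded in terms of its degree. Finally, (BD) shows that the average truncated norm of an Eisenstein series depends, up to a constant factor, only on the inducing datum. This lets us pass from $K$ to its degenerations.

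Section~\ref{sec:prelim} contains the estimates for characters and kernels, and Section~\ref{sec:hecke} constructs the amplifier. Theorem~\ref{thm:res} is proved in Section~\ref{sec:res}. Sections~\ref{sec:degen} and~\ref{sec:cont} prove Theorem~\ref{thm:cont}. Section~\ref{sec:limit} deduces Theorems~\ref{thm:main} and~\ref{thm:power}.

\section{Heights, characters, and kernels}\label{sec:prelim}

Until Section~\ref{sec:limit}, $G$ is simply connected, $\Q$-simple, and isotropic over $\Q$. Fix a maximal split torus $A_0$, a minimal parabolic subgroup $P_0\supset A_0$ with simple roots $\Delta_0$, and a maximal compact subgroup $\bK=\bK_\infty\bK_f$ of $G(\A)$ in good position \cite[I.1.4]{MW95}. Bruhat--Tits theory gives a smooth model $G\subset\GL_{d_0}$ over $\Z$ with $G(\widehat\Z)=\bK_f=\prod\bK_p$ and with $A_0$ diagonal. Write $\fg$ for its Lie algebra and $\bK(N)$ for the principal congruence subgroups of $\bK_f$. The \emph{level} of a subgroup is the least $N$ for which it contains $\bK(N)$. The level of a representation is that of its kernel. For an algebraic subgroup $H$ put $\bK_H=\bK_f\cap H(\A_f)$.

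The letters $C$ and $c,\delta$ denote large and small positive constants that depend only on these data and may change from line to line. The parameters $X,Y$ are at least $2$, and $T$ is larger than a fixed constant. We often use that a constant raised to the number of prime factors of $N$ is $O_\epsilon(N^\epsilon)$.

\subsection{Heights and constant terms}

For $g\in G(\A)$ let $\norm g=\prod_v\norm{g_v}$, where $\norm{g_v}$ is the larger of the operator norms of $g_v^{\pm1}$. Let $H\colon G(\A)\to\fa_0$ be the Iwasawa height. Let $T_1\in\fa_0$ satisfy $\langle\alpha,T_1\rangle=1$ for all $\alpha\in\Delta_0$, and scale the fundamental weights so that $\langle\varpi_\alpha,T_1\rangle=1$. Put
\[
\ell_\alpha(x)=\langle\varpi_\alpha,H(x)\rangle,\qquad
\ell(x)=\max_{\alpha\in\Delta_0,\ \gamma\in G(\Q)}\ell_\alpha(\gamma x),\qquad
\Omega_T=\{x\in[G]:\ell(x)\le T\}.
\]
The function $\ell_\alpha$ is left invariant under $P_\alpha(\Q)$, where $P_\alpha$ is the maximal parabolic subgroup attached to $\alpha$. Right translation by $g$ changes $\ell_\alpha$ and $\ell$ by at most $C\log(2\norm g)$. For a standard parabolic subgroup $P=MU$, let $I_P$ be the set of simple roots occurring in $U$.

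Fix a sufficiently large Siegel set $\Sieg$. Each $x\in\Sieg$ is the product of $\exp H(x)\in A_0(\R)$ and an element of a fixed compact set. Put $\varrho(x)=e^{\langle2\rho,H(x)\rangle}$. Reduction theory \cite[I.2]{MW95} gives
\begin{equation}\label{eq:volumes}
\vol([G]\smallsetminus\Omega_T)\ll e^{-cT},\qquad
\int_{x\in\Sieg,\ \ell(x)\le T}\varrho(x)\,dx\ll T^r,
\end{equation}
and
\begin{equation}\label{eq:count}
\#\{\gamma\in G(\Q):\norm{x^{-1}\gamma x}\le X\}\ll X^C\varrho(x)\qquad(x\in\Sieg).
\end{equation}
The last bound is standard for fixed $X$. The general case follows by covering $\{\norm g\le X\}$ with $O(X^C)$ translates of a fixed compact set.

\begin{lemma}[Position in the cusps]\label{lem:cusp}
Let $x\in\Sieg$, $L\ge1$, and $\ell(x)\ge CL$. If $\gamma\in G(\Q)$ and $\ell_\alpha(\gamma x)\ge\ell(x)-L$, then $\gamma\in P_\alpha(\Q)$ and $\langle\alpha,H(x)\rangle\ge\ell(x)-CL$.
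\end{lemma}

\begin{proof}
Let $y\in P_\alpha(\Q)\gamma x$ and write $\ell(x)T_1-H(y)=\sum c_\beta\beta^\vee$. By the definition of $\ell$, all $c_\beta$ are non-negative, and $c_\alpha\ll L$. Pairing with $\alpha$ gives $\langle\alpha,H(y)\rangle\ge\ell(x)-2c_\alpha$. Choose $y$ in a Siegel set for $P_\alpha$. The last inequality puts it in $\Sieg$, with $\langle\alpha,H(y)\rangle$ large. Two rationally equivalent points of $\Sieg$, one of which has large $\alpha$-coordinate, differ by an element of $P_\alpha(\Q)$ \cite[\S12]{Bor69}. Hence $\gamma\in P_\alpha(\Q)$, and we may take $y=x$ in the inequality.
\end{proof}

Let $\tau$ have level $N$. We regard $L^2(\tau)$ as a space of vector-valued functions on $[G]$. A \emph{test function} is an element $f\in C_c^\infty(G(\A^N))$ that is bi-$\bK_p$-invariant for all $p\nmid N$. Here $\A^N$ includes the real place. It acts on $L^2(\tau)$ by right convolution $R(f)$. We say that $f$ has \emph{size} $X$ if it is supported in $\{\norm g\le X\}$ and if $f$ and its first left and right derivatives are bounded by $X$. A convolution of boundedly many such functions has size $X^C$. Write $\phi_P$ for the constant term of $\phi$ along $P$.

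\begin{lemma}[Approximation by the constant term]\label{lem:ct}
Let $\phi=R(f)\psi$, where $\psi\in L^2(\tau)$ and $f$ has size $X$. Let $x\in\Sieg$ satisfy $\langle\alpha,H(x)\rangle\ge t\ge C\log(NX)$ for all $\alpha\in I_P$, and let $y=xg_0$ with $\norm{g_0}\le X$. Then
\[
|\phi(y)-\phi_P(y)|\le(NX)^Ce^{-t}\int_{\Sigma}|\psi(yg)|\,dg,
\]
where $\Sigma$ is the set of $g\in G(\A)$ whose norm is at most twice the largest norm on the support of $f$.
\end{lemma}

\begin{proof}
There is a fundamental domain for $U(\Q)\backslash U(\A)$ whose elements $u$ satisfy $(y^{-1}uy)_f\in\bK(N)$ and $|\log u_\infty|\le(NX)^C$. For these elements, $(y^{-1}uy)_\infty=\exp Z$ with $|Z|\le(NX)^Ce^{-t}$. Now
\[
\phi(uy)-\phi(y)=\int\bigl(f(\exp(-Z)g)-f(g)\bigr)\psi(yg)\,dg.
\]
Apply the mean value theorem and average over $u$.
\end{proof}

\subsection{Characters of the maximal compact subgroup}

Fix $N$. For $m\mid N$, an \emph{$m$-subgroup} of $\bK_f$ is a product $\prod_pH_p$, where $H_p$ is the kernel of the action of $\bK_p$ on $(\fg'\cap\fg_{\Z_p})\otimes\Z/m$ for some simple ideal $\fg'$ of $\fg_{\Q_p}$. These subgroups are normal, and there are $O_\epsilon(N^\epsilon)$ of them in all. Let $\fd(g)$ be the largest $m\mid N$ such that $g$ lies in an $m$-subgroup. Since $G$ is $\Q$-simple, a fixed non-trivial unipotent element of $G(\Z)$ has order $\gg m$ modulo every $m$-subgroup.

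The next lemma is an analogue for irreducible characters of the fixed-point estimates in \cite[\S5]{FL18a} and \cite[\S5]{ABB17}.

\begin{lemma}[A character bound]\label{lem:char}
For all sufficiently small $\delta>0$ and all irreducible $\tau$ of level $N$,
\[
|\tr\tau(g)|\ll\bigl(\fd(g)N^{-1/5}\bigr)^\delta\dim\tau\qquad(g\in\bK_f).
\]
\end{lemma}

\begin{proof}
The representation factors over the primes. It suffices to prove the bound for $N=p^n$, with an implied constant equal to $1$ for almost all $p$. We may omit finitely many pairs $(p,n)$, and assume that $\fd(g)=p^e$ with $e<n/5$. If $n=1$, then $g$ is non-central in every quasi-simple factor of $G(\FF_p)$. Gluck's theorem \cite{Glu95} bounds the normalized character by $Cp^{-1/2}$, which suffices for large $p$.

Let $n\ge2$ and $m=\max(1,\lfloor n/3\rfloor)\ge n/5$. The logarithm identifies $\bK_p(p^{n-m})/\bK_p(p^n)$ with $\fg_{\Z_p}/p^m$. The characters of this group occurring in $\tau$ form the $\bK_p$-orbit of a primitive linear form $\xi$ modulo $p^m$, and $g$ permutes their isotypic spaces. Choose a simple ideal $\fg'$ on which $\xi$ has norm $\gg1$. Choose $Z=(\Ad g-1)Z'$ of norm at least $p^{-e}$, with $Z'\in\fg'\cap\fg_{\Z_p}$. Then
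\[
|\tr\tau(g)|/\dim\tau\le\vol\{k\in\bK_p:|\varphi(k)|\le p^{-m}\},\qquad\varphi(k)=\xi(\Ad(k)Z).
\]
The module $\fg'$ is irreducible, and so is its reduction for large $p$. Hence $\sup|\varphi|\gg p^{-e}$.

Fix a dominant morphism $\Phi$ from an affine space to $G$ over $\Z$, given by a product of one-parameter unipotent subgroups. Pullback by $\Phi$ is injective on the matrix coefficients of $\Ad$. Thus for every $k\in\bK_p$ the polynomial $\varphi(k\Phi(\cdot))$ has bounded degree and a coefficient of absolute value $\gg p^{-e}$. All these implied constants are $1$ for large $p$. A primitive polynomial of bounded degree in a fixed number of variables over $\Z_p$ is divisible by $p^j$ on a set of measure at most $Cp^{-cj}$, with $C,c$ independent of $p$ \cite[Appendix]{FL18a}. Averaging over $k$ bounds the volume above by $O(p^{-c(m-e)})$. Since $m>e$, the constant is absorbed for large $p$ by decreasing $c$.
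\end{proof}

Write $\tau^U$ for the $\bK_U$-invariants of $\tau$.

\begin{corollary}[Level and dimension]\label{cor:level}
Let $P=MU$ be a proper standard parabolic subgroup and let $\tau$ have level $N$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\tau$ is irreducible, then $N^c\ll\dim\tau\le N^C$ and $\dim\tau^U\ll(\dim\tau)^{1-\delta}$.
\item The same holds if $\tau=\Ind_K^{\bK_f}1$. In this case, if $\tau=\bigoplus\tau_i$ with $\tau_i$ irreducible, then for each $\delta>0$ there is $\delta'>0$ with $\sum_i(\dim\tau_i)^{1-\delta}\ll(\dim\tau)^{1-\delta'}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bound for $\dim\tau$ is clear. An $m$-subgroup meets $\bK_U$ in a subgroup of index $\gg m$. Hence the mean of $\fd$ on $\bK_U$, and also on $\bK_f$, is $O_\epsilon(N^\epsilon)$. Insert Lemma~\ref{lem:char} into $\dim\tau^U=\int_{\bK_U}\tr\tau$ and $1=\int_{\bK_f}|\tr\tau|^2$. This proves (1).

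In (2), the constituents of dimension at most $D$ have level $O(D^C)$. Since $\tau$ embeds in the regular representation, their total dimension is $O(D^{C})$. Taking $D$ to be a small power of $\dim\tau$ gives the last assertion, and with it the bound for $\tau^U$. If $p^n$ exactly divides $N$ and $n\ge1$, the normal subgroup $\bK_p(p^{n-1})$ is not contained in $K$, so its invariants have at most half the dimension of $\tau$. Averaging the logarithm of the level over the constituents, we find one of level at least $N^{1/2}$. Thus $N^c\ll\dim\tau$ by (1).
\end{proof}

\subsection{Hilbert--Schmidt bounds}

In this subsection $\tau$ is irreducible of level $N$. Regard it as a function on $\prod_{p\mid N}G(\Q_p)$, extended by zero. The kernel of $R(f)$ is
\[
\mathcal K_f(x,y)=\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma y)\,\tau(x^{-1}\gamma y).
\]

\begin{lemma}[The non-central terms]\label{lem:kernel}
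If $f$ has size $X$, then
\[
\int_{\Omega_T}\Bigl|\tr\mathcal K_f(x,x)-\sum_{z\in Z_G(\Q)}f(z)\tr\tau(z)\Bigr|\,dx\ll X^CT^r(\dim\tau)^{1-\delta}.
\]
\end{lemma}

\begin{proof}
Fix $x\in\Sieg$ and an $m$-subgroup $\prod H_p$. Let $\mathcal G$ be the set of non-central $\gamma\in G(\Q)$ such that $\norm{x^{-1}\gamma x}\le X$ and $(x^{-1}\gamma x)_p\in H_p$ for all $p\mid N$. We claim that
\begin{equation}\label{eq:sieve}
\#\mathcal G\ll X^Cm^{-c}\varrho(x).
\end{equation}
Let $\alpha\in\Delta_0$ maximize $t=\langle\alpha,H(x)\rangle$. Write $G$ as a restriction of scalars of an absolutely simple group over a number field $F'$. The simple ideals of $\fg_{\Q_p}$ correspond to the places of $F'$ above $p$. If $\gamma\in\mathcal G$, the product formula for a non-zero entry of $\Ad\gamma-1$ over $F'$ gives $m\ll(Xe^t)^C$.

Fix a non-trivial $u=\exp Z$, with $Z$ rational in the root space of $\alpha$, such that $(y^{-1}uy)_f\in\bK_f$ for all $y\in\Sieg$. For $0\le j<c\min(m,e^t)$, the elements $x^{-1}u^jx$ have bounded norm and are distinct modulo $\prod H_p$. The products $\gamma u^j$ with $\gamma\in\mathcal G$ are therefore distinct. By \eqref{eq:count}, $\#\mathcal G\cdot\min(m,e^t)\ll X^C\varrho(x)$. Together with the bound for $m$, this proves \eqref{eq:sieve}.

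Apply Lemma~\ref{lem:char} with $\delta\le c$ and sum \eqref{eq:sieve} over the $m$-subgroups. The integrand is $O(X^C\varrho(x)N^{\epsilon-\delta/5}\dim\tau)$. Now use \eqref{eq:volumes} and Corollary~\ref{cor:level}.
\end{proof}

The squared Hilbert--Schmidt norm of $\psi\mapsto R(f)\psi(x)$ is $\tr\mathcal K_{f*f^*}(x,x)$. Hence
\begin{equation}\label{eq:HS}
\norm{1_ER(f)}_{\HS}^2\ll\vol(E)\norm f_2^2\dim\tau+X^CT^r(\dim\tau)^{1-\delta}\qquad(E\subset\Omega_T).
\end{equation}

Let $\Lambda^T$ be Arthur's truncation operator with parameter $TT_1$. It is an orthogonal projection on $L^2$ that commutes with $\bK$ and fixes the cusp forms. It does not change a function on $\Omega_T$, and $(\Lambda^T\psi)_{P_\alpha}(y)=0$ when $\ell_\alpha(y)>T$ \cite[\S1]{Art80}.

\begin{proposition}[Truncated convolution]\label{prop:HS}
If $f$ has size $X$, then for every measurable $\bK_f$-invariant $E\subset[G]$,
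\[
\norm{1_ER(f)\Lambda^T}_{\HS}^2\ll\vol(E)\norm f_2^2\dim\tau+X^CT^r(\dim\tau)^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Put $T'=T+C'\log(NX)$ with $C'$ large. On $E\cap\Omega_{T'}$ apply \eqref{eq:HS}. Suppose that $x\in\Sieg$ and $\ell(x)>T'$. By Lemma~\ref{lem:cusp} there is $\alpha$ with $\ell_\alpha(x)=\ell(x)$ and $\langle\alpha,H(x)\rangle\ge\ell(x)-C$. If $\psi=\Lambda^T\psi$, the constant term of $R(f)\psi$ along $P_\alpha$ vanishes at $x$. Lemma~\ref{lem:ct}, the Cauchy--Schwarz inequality, and \eqref{eq:count} give
\[
|R(f)\psi(x)|^2\ll(NX)^Ce^{-2\ell(x)}\varrho(x)\norm\psi^2.
\]
By \eqref{eq:volumes}, the complement of $\Omega_{T'}$ contributes $O((NX)^Ce^{-T'}\dim\tau)=O(1)$.
\end{proof}

Let $f_Y$ be a smooth, symmetric, non-negative function on $G(\R)$ of integral $2$, invariant under conjugation by $\bK_\infty$ and supported within distance $c/Y$ of the identity. We may take it of size $Y^C$. The operator $R(f_Y)$ is self-adjoint. It commutes with $\Lap$, which is a combination of the identity and the Casimir elements of $G(\R)$ and $\bK_\infty$. On the image of $\Pi_Y$ we have $\norm{R(\exp Z)v-v}\le|Z|Y\norm v$, so $R(f_Y)\ge1$ there. Applying \eqref{eq:HS} and Proposition~\ref{prop:HS} to $f_Y$ gives
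\begin{align}
\mass_Y(\Omega_T,L^2(\tau))&\ll Y^CT^r\dim\tau,\label{eq:trivial}\\
\mass_Y(E,L^2_{\cusp}(\tau))&\ll Y^C\bigl(\vol(E)\dim\tau+(\dim\tau)^{1-\delta}\bigr).\label{eq:cusp}
\end{align}

\section{Hecke operators and central characters}\label{sec:hecke}

Call a prime $q$ \emph{good} if $G$ is a split reductive group over $\Z_q$. The good primes have positive density. For each of them fix a split maximal torus $A_q\supset A_0$ over $\Z_q$, with Weyl group $W$. Only finitely many configurations of the root datum of $A_q$ and the subtorus $A_0$ occur. The Satake isomorphism identifies the spherical Hecke algebra at $q$ with the $W$-invariants in the group algebra of $A_q(\Q_q)/A_q(\Z_q)$. A \emph{parameter} of an irreducible spherical representation is a corresponding unramified character of $A_q(\Q_q)$.

We recall Langlands' criterion \cite[I.4.11]{MW95}. If $\phi$ is a square-integrable automorphic form and $P=MU$ is proper, then the real part of every exponent of $\delta_P^{-1/2}\phi_P$ under the split center $A_M$ pairs negatively with $\varpi_\alpha^\vee$ for all $\alpha\in I_P$. In particular a residual representation is non-tempered at every good prime where it is spherical. The same is true of a representation unitarily induced from a residual representation of a Levi subgroup.

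In this section and the next, $\tau$ is irreducible of level $N$. Put
\begin{equation}\label{eq:X}
X=C_\eta YN^\eta,
\end{equation}
where $\eta>0$ is a small constant to be chosen. Let $\mathcal Q$ be the set of good primes $q\le X$ not dividing $N$. We take $C_\eta$ so large that $\#\mathcal Q\ge X^{1/2}$.

\begin{lemma}[The amplifier]\label{lem:amp}
Fix a non-zero cocharacter $\nu$ of $A_0$. There is $\eta_0>0$ with the following property. Given numbers $\xi_q$ of modulus one for $q\in\mathcal Q$, there is a self-adjoint test function $f$ of size $X^C$, commuting with $\Lap$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\norm f_2^2\ll Y^CX^{-1/2}$, and convolution by $f$ has norm $O(1)$ on $L^2(G(\A^N))$.
\item Let $\pi$ be an irreducible unitary representation of $G(\A)$. Suppose that for each $q\in\mathcal Q$, either $\pi_q$ is non-tempered or it has a parameter $\chi_q$ with $|\chi_q(\nu(q))-\xi_q|\le\eta_0$. Then $R(f)\ge1$ on $\Pi_Y\pi(\tau)$.
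\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the space of $W$-orbits of parameters $\chi$ with $\bar\chi^{-1}\in W\chi$. It contains the parameters of all unitary spherical representations. Self-adjoint generators of the Hecke algebra embed it as a closed subset of a Euclidean space, independently of $q$. Let $\mathcal X_c$ be the compact subset of unitary parameters. By Macdonald's formula, the Plancherel measure $\mu_q$ is at most $C$ times the image of Haar measure on $\mathcal X_c$.

The closure of $\mathcal X\smallsetminus\mathcal X_c$ meets $\mathcal X_c$ only at parameters with non-trivial stabilizer, and these form a null set. For $|\xi|=1$, let $\mathcal Z$ be the union of this closure and the set of orbits containing a $\chi$ with $|\chi(\nu(q))-\xi|\le2\eta_0$. Then $\mathcal Z$ is closed and $\mathcal Z\cap\mathcal X_c$ has Haar measure $O(\eta_0)$.

If $\eta_0$ is small, there is a real polynomial $\Phi$ with $\Phi\ge2$ on $\mathcal Z$ and $\int\Phi\,d\mu_q\le1$ for all $q$. Indeed, take a continuous function $\varphi\ge0$ equal to $2$ on $\mathcal Z$ and with Haar integral $O(\eta_0)$. Suppose that $\mathcal X_c$ lies in the ball of radius $R/2$. Approximate $\varphi$ from above by a polynomial on the ball of radius $2R$, and add a high power of $|x|^2/R^2$.

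Letting $\xi$ run through a finite $\eta_0$-net gives finitely many polynomials. For each $q$, choose one with $|\xi-\xi_q|\le\eta_0$, and let $\Phi_q$ be the Hecke operator at $q$ with transform $\Phi-\int\Phi\,d\mu_q$. Its eigenvalue on $\pi_q$ in (2) is at least $1$. It has size $q^C$, its transform is bounded on $\mathcal X_c$, and it vanishes on $\bK_q$. The $\Phi_q$ therefore have disjoint supports and bounded $L^2$-norms. Take $f=f_Y\otimes(\#\mathcal Q)^{-1}\sum_q\Phi_q$.
\end{proof}

Let $P=MU$ be a proper standard parabolic subgroup. Cuspidal representations $\sigma$ of $M(\A)$ are normalized to be trivial on $A_M(\R)^\circ$. Let $\mathcal A_\sigma$ be the space induced from the $\sigma$-isotypic part of the cuspidal spectrum of $M$, and let $E(\phi,\lambda)$ be the Eisenstein series of $\phi\in\mathcal A_\sigma$ at $\lambda\in i\fa_M^*$. On the isotypic part of a $\bK_\infty$-type $\kappa$, the operator $\Lap$ acts by a scalar
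\begin{equation}\label{eq:Lap}
\Lap(\sigma,\kappa)+|\lambda|^2,\qquad\Lap(\sigma,\kappa)\ge1.
\end{equation}
For a non-zero cocharacter $\nu$ of $A_M$, the composite $\omega_\sigma\circ\nu$ with the central character is a character of $\A^\times/\Q^\times\R_{>0}=\widehat\Z^\times$. Let $\mathcal E_{P,\nu,\chi}\subset L^2_{\cont}$ be the closed span of the wave packets attached to the $\sigma$ with $\omega_\sigma\circ\nu=\chi^{-1}$. Let $\mathcal E_{\res}\subset L^2_{\cont}$ be the part induced from the residual spectra of proper Levi subgroups.

\begin{proposition}[A fixed central character]\label{prop:fixed}
Let $\mathcal E$ be $\mathcal E_{\res}$ or $\mathcal E_{P,\nu,\chi}$. For fixed $\nu$, uniformly in $\chi$ and in the irreducible representation $\tau$,
\[
\norm{\Lambda^T\Pi_Y|_{\mathcal E(\tau)}}_{\HS}^2\ll Y^CT^r(\dim\tau)^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Consider $\mathcal E_{P,\nu,\chi}$ and write $\langle\lambda,\nu\rangle=it$. On the image of $\Pi_Y$ we have $|t|\ll Y$ by \eqref{eq:Lap}. At $q\in\mathcal Q$, the spherical constituent of the induced representation has a parameter whose value at $\nu(q)$ is $q^{-it}$ times a number depending only on $\chi$ and $q$. Divide the range of $t$ into $O(Y\log X)$ intervals of length $\eta_0/\log X$. For each interval, Lemma~\ref{lem:amp} gives $f$ with $R(f)\ge1$ on the corresponding subspace $\mathcal V$ of $\Pi_Y\mathcal E(\tau)$. The projections onto these subspaces commute, and the subspaces span $\Pi_Y\mathcal E(\tau)$. By Proposition~\ref{prop:HS},
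\[
\norm{\Lambda^T|_{\mathcal V}}_{\HS}^2\le\norm{\Lambda^TR(f)}_{\HS}^2\ll Y^CX^{-1/2}\dim\tau+X^CT^r(\dim\tau)^{1-\delta}.
\]
Sum over the intervals, take $\eta$ small, and use Corollary~\ref{cor:level}. For $\mathcal E_{\res}$ a single $f$ suffices.
\end{proof}

\section{The residual spectrum}\label{sec:res}

Let $f$ be any function given by Lemma~\ref{lem:amp}, and fix $q\in\mathcal Q$. Let $H_q\colon A_q(\Q_q)\to X_*(A_q)\otimes\R$ be the height map of $A_q$. We identify its target with the dual space by the Killing form. Then each $\varpi_\alpha^\vee$ is a positive multiple of $\varpi_\alpha$.

Decompose $L^2_{\res}$ into irreducible summands $\pi$. If $\pi(\tau)\ne0$, choose a parameter $\chi_\pi$ of $\pi_q$ and write $|\chi_\pi(a)|=e^{(\mu_\pi,H_q(a))}$. The root hyperplanes and the hyperplanes $(w\mu,\varpi_\alpha)=0$, for $w\in W$ and $\alpha\in\Delta_0$, divide $X_*(A_q)\otimes\R$ into boundedly many relatively open rational cones. It suffices to bound the dimension of
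\[
V=\bigoplus_\pi\Pi_Y\pi(\tau),
\]
where the sum is over finitely many summands with $\mu_\pi$ in one fixed cone. This space is finite-dimensional by admissibility.

\subsection{Two recurrences}

Choose $a\in A_q(\Q_q)$ with $H_q(a)$ in the same cone. Then $H_q(a)$ and $\mu_\pi$ lie in a common closed Weyl chamber, so $|\chi_\pi(a)|\ge1$. Define an operator $B$ on $V$ by
\[
B=\chi_\pi(a)R(f)\quad\text{on }\Pi_Y\pi(\tau).
\]
All its eigenvalues have modulus at least one.

For a standard $P=MU$, the spherical Hecke algebra of $M(\Q_q)$ acts on right $\bK_q$-invariant functions on $M(\Q)U(\A)\backslash G(\A)$ by
\begin{equation}\label{eq:action}
(s\cdot\varphi)(x)=\int_{M(\Q_q)}s(m)\delta_P(m)^{-1/2}\varphi(xk^{-1}m)\,dm,
\end{equation}
where $k\in\bK_q$ and $x_q\in P(\Q_q)k$. Under the Satake isomorphisms, this extends the action of the Hecke algebra of $G(\Q_q)$. Put
\[
W_P^-=\{w\in W:(H_q(wa),\varpi_\alpha)<0\text{ for all }\alpha\in I_P\}.
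\]

\begin{lemma}[Recurrences]\label{lem:rec}
There is an integer $d$, depending only on $G$, such that for $\phi\in V$ the vectors $\psi_j=B^j\phi$ satisfy
\begin{align}
\psi_d&=\sum_{i=1}^dR(f^{*i}*t_i)\psi_{d-i},\label{eq:rec1}\\
(\psi_d)_P&=\sum_{i=1}^ds_{P,i}\cdot\bigl(R(f^{*i})\psi_{d-i}\bigr)_P\qquad(P\ne G).\label{eq:rec2}
\end{align}
Here $t_i$ and $s_{P,i}$ are spherical functions on $G(\Q_q)$ and $M(\Q_q)$ independent of $\phi$. Up to sign, their Satake transforms are sums of boundedly many products of $i$ elements $wa$. For $s_{P,i}$ only $w\in W_P^-$ occur.
\end{lemma}

\begin{proof}
The polynomial $\prod_{w\in W}(Z-wa)$ has coefficients in the Hecke algebra of $G(\Q_q)$. Its value at $Z=\chi_\pi(a)$ annihilates $\pi(\tau)$.

The set $W_P^-$ is stable under left multiplication by $W_M$. Hence $p(Z)=\prod_{w\in W_P^-}(Z-wa)$ has coefficients in the Hecke algebra of $M(\Q_q)$. That algebra is generated by a bounded number $b$ of elements as a module over the Hecke algebra of $G(\Q_q)$. For $\phi\in\Pi_Y\pi(\tau)$, the module generated by $\phi_P$ therefore has dimension at most $b$. Its eigencharacters have the form $w\chi_\pi$, and their restrictions to $A_M(\Q_q)$ are local components of exponents of $\delta_P^{-1/2}\phi_P$. Langlands' criterion gives $(w\mu_\pi,\varpi_\alpha)<0$ for $\alpha\in I_P$. By the choice of $a$, this means that $w\in W_P^-$. Since $(w\chi_\pi)(wa)=\chi_\pi(a)$, the element $p(\chi_\pi(a))$ is nilpotent on the module, and its $b$-th power annihilates $\phi_P$.

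Multiply both monic polynomials by powers of $Z$ to reach a common degree $d$, and apply the resulting relations to $R(f^{*d})\phi$.
\end{proof}

\subsection{A weighted norm}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $X_1=X^C$ be twice a common size of $f,\dots,f^{*d}$. Take $L=C\log X$ so large that $|\ell(xg)-\ell(x)|\le L/2$ whenever $\norm g\le X_1$. Since $q\le X$ and the cone is rational, we can choose $a$ with $\norm a\le X^C$ such that each negative number among the $(H_q(wa),\varpi_\alpha)$ is at most $-L$. Then $f^{*i}*t_i$ has size $X^C$, and $s_{P,i}$ is bounded by $X^C$ and supported in $\{\norm m\le X^C\}$. On the support of $s_{P,i}$ we have
\begin{equation}\label{eq:inward}
\langle\varpi_\alpha,H(m)\rangle\le-L\qquad(\alpha\in I_P).
\end{equation}
The transform of $t_i$ is bounded on the unitary parameters. By Lemma~\ref{lem:amp},
\begin{equation}\label{eq:L2}
\norm{f^{*i}*t_i}_2^2\ll Y^CX^{-1/2}.
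\end{equation}

Let $\beta\ge1$ and $C'$ be large constants, to be chosen in that order. Put $T=C'\log(NX)$ and
\[
\vartheta(x)=\exp\bigl(-\beta\max(0,\ell(x)-T)\bigr),\qquad
\norm\phi_*^2=\sum_{j=0}^{d-1}4^j\norm{\vartheta\psi_j}^2 .
\]
This is a Hilbert norm on $V$, and
\begin{equation}\label{eq:shift}
\norm{B\phi}_*^2\le\tfrac14\norm\phi_*^2+4^{d-1}\norm{\vartheta\psi_d}^2.
\end{equation}

\textbf{Step 1}: We estimate $\vartheta\psi_d$ outside $\Omega_{T+L}$. Let $x\in\Sieg$ with $\ell(x)>T+L$. Take $L'=C\log X$ so large that every translation occurring in \eqref{eq:action} for the functions $s_{P,i}$ changes each $\ell_\alpha$ by at most $L'-L$. Define $P$ by
\[
I_P=\{\alpha\in\Delta_0:\ell_\alpha(x)\ge\ell(x)-L'\}.
\]
By Lemma~\ref{lem:cusp}, this set is non-empty and $\langle\alpha,H(x)\rangle\ge T-C\log X$ for $\alpha\in I_P$.

Let $y=xk^{-1}m$ be a point occurring in \eqref{eq:action} for $s_{P,i}$. We claim that $\ell(y)\le\ell(x)-L$. If $\ell_\alpha(\gamma x)<\ell(x)-L'$, then $\ell_\alpha(\gamma y)\le\ell(x)-L$ by the choice of $L'$. Otherwise Lemma~\ref{lem:cusp} gives $\gamma\in P_\alpha(\Q)$, so $\alpha\in I_P$. In that case $\ell_\alpha(\gamma y)=\ell_\alpha(y)\le\ell_\alpha(x)-L$ by \eqref{eq:inward}. This proves the claim.

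Use \eqref{eq:rec1} and Lemma~\ref{lem:ct} to replace $\psi_d(x)$ by $(\psi_d)_P(x)$. Expand the latter by \eqref{eq:rec2}. At each point $y$, use Lemma~\ref{lem:ct} again to replace the constant term by the function itself. We obtain
\[
|\psi_d(x)|\le\sum_{j<d}\int_{\norm g\le X^C}\Bigl((NX)^Ce^{-T}+X^C1_{\{\ell(xg)\le\ell(x)-L/2\}}\Bigr)|\psi_j(xg)|\,dg.
\]
The ratio $\vartheta(x)/\vartheta(xg)$ is at most $X^{C\beta}$ in this integral. It is at most $e^{-\beta L/2}$ where the indicator is non-zero. By Minkowski's inequality,
\[
\norm{(1-1_{\Omega_{T+L}})\vartheta\psi_d}\le\bigl((NX)^{C\beta}e^{-T}+X^Ce^{-\beta L/2}\bigr)\sum_{j<d}\norm{\vartheta\psi_j}.
\]
The constants $C$ do not depend on $\beta$, $C'$, or $\eta$. Choosing $\beta$ and then $C'$, we make the factor in parentheses as small as we please. Now \eqref{eq:shift} gives
\begin{equation}\label{eq:LY}
\norm{B\phi}_*^2\le\tfrac12\norm\phi_*^2+4^{d-1}\norm{\mathcal N\phi}^2,\qquad\mathcal N\phi=1_{\Omega_{T+L}}\vartheta\psi_d.
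\end{equation}

\textbf{Step 2}: We bound the Hilbert--Schmidt norm of $\mathcal N$ on $(V,\norm\cdot_*)$. The maps $\phi\mapsto\vartheta\psi_j$, $j<d$, have norm at most one. By \eqref{eq:rec1},
\[
\norm{\mathcal N}_{\HS}\le\sum_{i=1}^d\norm{1_{\Omega_{T+L}}\vartheta R(f^{*i}*t_i)\vartheta^{-1}}_{\HS}.
\]
The weights multiply the kernel by at most $X^{C\beta}$, and leave it unchanged when $\ell(x)\le T-C\log X$. The remaining points $x$ have volume $O(X^Ce^{-cT})$. For $C'$ large, \eqref{eq:HS} and \eqref{eq:L2} therefore give
\[
\norm{\mathcal N}_{\HS}^2\ll Y^CX^{-1/2}\dim\tau+X^{C\beta}T^r(\dim\tau)^{1-\delta}.
\]
Now choose $\eta$ small in \eqref{eq:X}. By Corollary~\ref{cor:level}, $\norm{\mathcal N}_{\HS}^2\ll Y^C(\dim\tau)^{1-\delta}$.

\textbf{Step 3}: The squared Hilbert--Schmidt norm of an operator is at least the sum of the squared moduli of its eigenvalues. Summing \eqref{eq:LY} over an orthonormal basis of $(V,\norm\cdot_*)$, we get
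\[
\dim V\le\tfrac12\dim V+4^{d-1}\norm{\mathcal N}_{\HS}^2.
\]
The theorem follows.
\end{proof}

\section{Degeneration of congruence subgroups}\label{sec:degen}

Fix a proper standard $P=MU$, with opposite $M\bar U$ and projection $\pr\colon P\to M$. Fix a cocharacter $\nu$ of $A_M$ whose grading $\fg=\bigoplus\fg_j$ has $\fg_{>0}=\fu=\Lie U$ and $\fg_{<0}=\bar\fu$. For a character $\chi$ of $\widehat\Z^\times$, let $\tau^U[\chi]$ be the $\chi$-eigenspace of $\tau^U$ under $\nu(\widehat\Z^\times)$. It is a representation of $\bK_M$.

\begin{proposition}[Separation of characters]\label{prop:sep}
Let $\epsilon>0$, let $K\subset\bK_f$ be open of level $N$, and put $\tau=\Ind_K^{\bK_f}1$. There are representations $\tau_\chi$ of $\bK_f$, of level dividing $N^C$, such that $\tau^U[\chi]$ embeds in $\tau_\chi^U$ for every $\chi$, and
\[
\sum_\chi\dim\tau_\chi\ll_\epsilon N^\epsilon\dim\tau.
\]
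\end{proposition}

Volumes in groups and Lie algebras over $\Z_p$ or $\widehat\Z$ are normalized so that the integral points have volume one. Implied constants are independent of $p$.

\subsection{Graded lattices}

For a lattice $\fk\subset\fg_{\Q_p}$, let $\gr_j\fk$ be the projection of $\fk\cap\fg_{\ge j}$ to $\fg_j$, and put $\gr\fk=\bigoplus\gr_j\fk$. This operation preserves volumes, also for lattices in $\fu$ and $\bar\fu$. It takes Lie subalgebras to Lie subalgebras. Put
\[
\fn(\fk)=\{Z\in\bar\fu_{\Z_p}:[Z,\gr\fk]\subset\gr\fk\}.
\]
This is a graded Lie subalgebra of $\bar\fu_{\Z_p}$.

\begin{lemma}[The average size of the normalizer]\label{lem:volume}
For every prime $p$ and every lattice $\fk\subset\fg_{\Q_p}$,
\[
\int_{\bK_p}\vol\bigl(\fn(\Ad(g)\fk)\bigr)^{-1}dg\ll1.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak t(\fk)$ be the set of $Z\in\bar\fu_{\Q_p}$ such that
\[
[Z,\fk\cap\fg_{\ge j}]\subset\fk+\fg_{\ge j}\qquad\text{for all }j.
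\]
It is a lattice, since $P$ is the stabilizer of the filtration. Suppose that $Z\in\mathfrak t(\fk)\cap\fg_{\ge-i}$, with $i>0$, and $Z'\in\fk\cap\fg_{\ge j}$. Then $[Z,Z']\in(\fk\cap\fg_{\ge j-i})+\fg_{\ge j}$, so $[Z_{-i},Z'_j]\in\gr_{j-i}\fk$. Thus $\gr(\mathfrak t(\fk)\cap\bar\fu_{\Z_p})\subset\fn(\fk)$. Moreover $\mathfrak t(\fg_{\Z_p})$ contains $\bar\fu_{\Z_p}$, with equality for almost all $p$. Hence
\begin{equation}\label{eq:tangent}
\vol\fn(\fk)\gg\vol\bigl(\mathfrak t(\fk)\cap\mathfrak t(\fg_{\Z_p})\bigr).
\end{equation}

Embed $P\backslash G$ in a product of Grassmannians by $g\mapsto(\Ad(g)^{-1}\fg_{\ge j})_j$, and identify its tangent space at $g\in\bK_p$ with $\bar\fu_{\Q_p}$. A basis of $\fk$ gives standard affine charts on these Grassmannians. Every point has integral coordinates in one of them. In such a chart, a tangent vector belongs to $\mathfrak t(\Ad(g)\fk)$ exactly when the differentials of all coordinates are integral on it. The same applies to $\fg_{\Z_p}$.

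Using both sets of charts, we partition $(P\backslash G)(\Q_p)$ into boundedly many pieces. Each has integral-valued coordinates $z_1,\dots,z_s$, which are rational functions of bounded degree, and on it
\[
\mathfrak t(\Ad(g)\fk)\cap\mathfrak t(\fg_{\Z_p})=\{Z:|dz_i(Z)|\le1\text{ for all }i\}.
\]
By \eqref{eq:tangent}, the integral over a piece is $\ll\int\max_I|dz_I|$, where $I$ runs over the sets of $\dim U$ indices. This is its canonical volume in the sense of Serre and Oesterl\'e \cite{Oes82}. By B\'ezout's theorem, the map $z_I$ to $\Z_p^{\dim U}$ has fibers of bounded cardinality on the locus where it is \'etale. Hence $\int|dz_I|\ll1$.
\end{proof}

\subsection{From lattices to subgroups}

For levels $p^n$ with $n$ bounded we cannot afford to lose a power of $p$. The next lemma handles this range. Its first assertion is a case of the correspondence of Nori \cite{Nor87} and Finis--Lapid \cite[\S3]{FL18a}. We use $\gr$ and $\fn$ for submodules of $\fg_{\Z/p^n}$ through their inverse images.

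\begin{lemma}[Bounded exponents]\label{lem:bounded}
Fix $n\ge1$ and let $p$ be sufficiently large. Let $K$ be a subgroup of $G(\Z/p^n)$, and let $\fk$ be the additive span of the logarithms of its unipotent elements. Then $\fk$ is a Lie subalgebra. If $J$ is the group generated by $\exp(\gr_{>0}\fk)$ and $\exp\fn(\fk)$, then
\[
\pr(J\cap P)\subset\pr(K\cap P).
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for infinitely many $p$, and take a non-principal ultraproduct. By Cohen's theorem, the ultraproduct of the rings is $\FF[t]/(t^n)$, where $\FF$ is a pseudofinite field of characteristic zero. The points of $G$, $P$, and $U$ over it are the $\FF$-points of algebraic groups $\mathbf G$, $\mathbf P$, and $\mathbf U$. We keep the notation $K,\fk,J$ for the ultraproducts and prove the assertions for them.

We use the theorem of Hrushovski--Pillay \cite[\S2]{HP95} in the following form. A subgroup of $\mathbf G(\FF)$ generated by unipotent groups $\exp(\FF Z)$ is a product of finitely many of them, and it has finite index in the $\FF$-points of its Zariski closure. Since $\FF$ is divisible, it contains every unipotent $\FF$-point of the closure.

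If $Z$ is nilpotent and $\exp Z\in K$, then $\exp(\FF Z)\subset K$, because in each factor the scalar multiples of $Z$ are integer multiples. Each element of $\fk$ is a sum of boundedly many logarithms, so $\fk$ is their $\FF$-span. It is stable under $\Ad(\exp\FF Z)$ for each logarithm $Z$, hence is a Lie algebra. It is therefore the Lie algebra of the Zariski closure of the group generated by the unipotent elements of $K$. It follows that
\begin{equation}\label{eq:exp}
\exp Z\in K\qquad\text{for every nilpotent }Z\in\fk.
\end{equation}

By the bounded generation statement, $J$ is the group generated by $\exp(\gr_{>0}\fk)$ and $\exp\fn(\fk)$ in $\mathbf G(\FF)$. Its Zariski closure is generated by unipotent subgroups and normalized by $\nu$. It thus has a $\nu$-stable Levi decomposition $\mathbf S\ltimes\mathbf R$, with $\mathbf S$ semisimple and $\mathbf R$ unipotent. Its Lie algebra lies in the graded algebra $\gr\fk+\fn(\fk)$. In that algebra, $\gr\fk$ is an ideal containing all elements of non-negative degree. The algebra $\fs=\Lie\mathbf S$ is generated by elements of non-zero degree, so each of its simple ideals has non-zero elements of positive degree. Hence $\fs\subset\gr\fk$.

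We claim that $\Ad(u)\fs\subset\fk$ for some $u\in\mathbf U(\FF)$. Choose a linear map $\iota\colon\fs\to\fk$ such that $\iota-\mathrm{id}$ raises degrees. Suppose that the defect $[\iota x,\iota y]-\iota[x,y]$ raises degrees by at least $j\ge1$. Its part of degree $j$ is a $2$-cocycle of $\fs$ with values in $\gr\fk$. By Whitehead's lemma it is the coboundary of a cochain of degree $j$. Modifying $\iota$ by a lift of this cochain increases $j$. After finitely many steps $\iota$ is a homomorphism. The lowest part of $\iota-\mathrm{id}$ is then a $1$-cocycle with values in $\Lie\mathbf G$. By Whitehead's lemma again, it is removed by conjugating with the exponential of an element of positive degree. Repeating this gives $\iota=\Ad(u)|_{\fs}$, as claimed.

Write an element of $J\cap\mathbf P$ as $sv$, with $s\in\mathbf S(\FF)$ and $v\in\mathbf R(\FF)$. Both factors lie in $\mathbf P$, since the decomposition is $\nu$-equivariant. The element $s$ is a product of unipotent elements of $\mathbf S(\FF)$. By \eqref{eq:exp}, $usu^{-1}\in K\cap\mathbf P$, and its projection is $\pr(s)$. Finally $\pr(v)=\exp Z_0$ with $Z_0\in\gr_0\fk$ nilpotent. Any lift $Z\in\fk\cap\Lie\mathbf P$ of $Z_0$ is nilpotent, so $\exp Z\in K\cap\mathbf P$ projects to $\pr(v)$.
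\end{proof}

\begin{lemma}[The local subgroups]\label{lem:local}
Fix $\epsilon>0$. To each open subgroup $K\subset\bK_p$ of level $p^n$, $n\ge1$, one can attach a lattice $\fk(K)$ and an open subgroup $J=J(K)\subset\bK_p$ of level at most $p^{Cn}$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\fk(gKg^{-1})=\Ad(g)\fk(K)$ for $g\in\bK_p$.
\item $J$ is normalized by $\nu(\Z_p^\times)$, and by $\pr(b)$ for every $b\in\bK_p\cap P$ that normalizes $K$.
\item $\pr(J\cap P)\subset\pr(K\cap P)$.
\item $\vol(J\cap U)\vol(J\cap\bar U)\gg_\epsilon p^{-\epsilon n}\vol(K\cap U)\vol\fn(\fk(K))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first give a construction for all $p$ and $n$. By \cite[Theorem~3.10]{DDMS99}, the group $K\cap\bK_p(p^2)$ has a uniform characteristic subgroup $K'$ of index at most $p^C$. We choose it compatibly with conjugation. Put $\fk=p^2\log K'$. By the correspondence between uniform groups and powerful Lie lattices \cite[\S2.2]{FL18a}, we have $[\fk,\fk]\subset p^2\fk$, and $\exp\fk$ is a subgroup of $K$ of index at most $p^C$. The lattice $\mathfrak j=\gr\fk+p^2\fn(\fk)$ satisfies $[\mathfrak j,\mathfrak j]\subset p^2\mathfrak j$, so $J=\exp\mathfrak j$ is a group.

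An element $b$ as in (2) normalizes $\fk$, so $\pr(b)$ normalizes $\gr\fk$ and $\fn(\fk)$. This gives (2). We also have
\[
\pr(J\cap P)=\exp(\gr_0\fk)=\pr\exp(\fk\cap\fg_{\ge0}),
\]
which gives (3). The inequality in (4) holds with $p^{-C}$ in place of $p^{-\epsilon n}$. This suffices when $n\ge C/\epsilon$, and for any finite set of pairs $(p,n)$.

In the remaining cases $n$ is bounded and $p$ is large. Take the inverse images of $\fk$ and $J$ from Lemma~\ref{lem:bounded}. Properties (1) and (2) follow as before, and (3) is the conclusion of that lemma. Since $\log(K\cap U)\subset\fk\cap\fu$, property (4) holds with no loss.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
For $g\in\bK_f$ put $K^g=gKg^{-1}$, $K_p^g=K^g\cap\bK_p$, and $K_M^g=\pr(K^g\cap P)$. Mackey's formula gives
\[
\tau^U=\bigoplus_{g\in\bK_P\backslash\bK_f/K}\Ind_{K_M^g}^{\bK_M}1.
\]
The group $K^g$ normalizes each $K_p^g$. By Lemma~\ref{lem:local},
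\[
J_g=K_M^g\prod_{p\mid N}J(K_p^g)\prod_{p\nmid N}\bK_p
\]
is a group normalized by $A=\nu(\widehat\Z^\times)$, and $\pr(J_g\cap P)=K_M^g$. In particular $A\cap J_g=A\cap K_M^g$. For a character $\chi$ of $A$ trivial on this intersection, extend $\chi$ trivially on $J_g$ and put $\tau_{g,\chi}=\Ind_{AJ_g}^{\bK_f}\chi$. For other $\chi$ put $\tau_{g,\chi}=0$. When $\tau_{g,\chi}\ne0$, the trivial double coset contributes $\Ind_{AK_M^g}^{\bK_M}\chi$ to $\tau_{g,\chi}^U$. This is the $\chi$-eigenspace of $\Ind_{K_M^g}^{\bK_M}1$. Thus $\tau_\chi=\bigoplus_g\tau_{g,\chi}$ has the required embedding, and
\[
\sum_\chi\dim\tau_\chi=\sum_g\vol(J_g)^{-1}.
\]

The group $\bK_U$ is a product of pro-$p$ groups for distinct primes. Hence $K^g\cap U=\prod_p(K_p^g\cap U)$, even if $K$ is not factorizable. Put $v(g)=\prod_{p\mid N}\vol\fn(\fk(K_p^g))$. Computing in the big cell at the primes dividing $N$ gives
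\[
\vol(J_g)\gg_\epsilon N^{-2\epsilon}v(g)\vol(K_M^g)\vol(K^g\cap U)=\frac{N^{-2\epsilon}v(g)}{[\bK_P:K^g\cap P]}.
\]
Also $[\bK_P:K^g\cap P]=\vol(\bK_PgK)\dim\tau$. Choose each representative $g$ so as to maximize $v$ on its double coset. Then
\[
\sum_g\vol(J_g)^{-1}\ll_\epsilon N^{2\epsilon}\dim\tau\int_{\bK_f}v(g)^{-1}dg\ll_\epsilon N^{3\epsilon}\dim\tau
\]
by Lemma~\ref{lem:local}(1) and Lemma~\ref{lem:volume}.
\end{proof}

\section{The continuous spectrum}\label{sec:cont}

Let $P=MU$ be proper and standard, and put $r_M=\dim\fa_M$. Call a cuspidal representation $\sigma$ of $M(\A)$ \emph{regular} if $w\sigma\not\simeq\sigma$ for every non-trivial $w\in N_G(M)(\Q)/M(\Q)$. For such $\sigma$, the wave packet map $L^2(i\fa_M^*,\mathcal A_\sigma)\to L^2([G])$ is an isometry up to a fixed constant.

\subsection{Truncated norms}

Let $\sigma$ be regular, and let $M_{Q'|Q}(\lambda)$ be the global intertwining operators between parabolic subgroups with Levi factor $M$. They are unitary for $\lambda\in i\fa_M^*$. If $Q$ and $Q'$ are adjacent along a reduced root $\beta$ of $Q$, the operator depends only on $s=\langle\lambda,\beta^\vee\rangle$. A \emph{logarithmic derivative of type $\pm\beta$} is an operator on $\mathcal A_\sigma$ of the form
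\[
\mathsf D(\lambda)=-M_{Q|P}(\lambda)^{-1}\,M_{Q'|Q}(s)^{-1}M_{Q'|Q}'(s)\,M_{Q|P}(\lambda).
\]
It is self-adjoint for imaginary $\lambda$. The next lemma combines results of Langlands, Arthur, and Finis--Lapid--M\"uller.

\begin{lemma}[The Maass--Selberg relation]\label{lem:MS}
For a $\bK$-finite $\phi\in\mathcal A_\sigma$ and $\lambda\in i\fa_M^*$,
\[
\norm{\Lambda^TE(\phi,\lambda)}^2=\sum_\iota c_\iota(T)\bigl\langle\mathsf D_{\iota,1}(\lambda)\cdots\mathsf D_{\iota,m_\iota}(\lambda)\phi,\phi\bigr\rangle.
\]
The finite index set and the coefficients are independent of $\sigma$, and $c_\iota(T)\asymp T^{r_M-m_\iota}$. The factors in each term are logarithmic derivatives of linearly independent types. Every linearly independent set of types occurs, including the empty set.
\end{lemma}

\begin{proof}
Since $\sigma$ is regular, the terms indexed by two different Weyl elements vanish in Langlands' inner product formula \cite[\S4]{Art80}, \cite[\S15]{Art05}. What remains is the number attached to the product of the $(G,M)$-families
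\[
e^{\langle\zeta,Y_Q(T)\rangle}\quad\text{and}\quad\bigl\langle M_{Q|P}(\lambda)^{-1}M_{Q|P}(\lambda+\zeta)\phi,\phi\bigr\rangle
\]
in the variable $\zeta$. The points $Y_Q(T)$ are, up to fixed translations, the projections of the Weyl translates of $TT_1$ to $\fa_M$.

Arthur's splitting formula \cite[\S17]{Art05} writes this number as a sum with positive coefficients over the pairs of Levi subgroups $L_1,L_2$ with $\fa_M=\fa_M^{L_1}\oplus\fa_M^{L_2}$. The first family contributes the volume of a face of the convex hull of the $Y_Q(T)$, which is $\asymp T^{\dim\fa_M^{L_1}}$. The second contributes a conjugate of the operator induced from the corresponding family for $L_2$. By \cite[Theorem~4]{FLM11}, that operator is a sum over the ordered bases of $\fa_M^{L_2}$ consisting of positive reduced coroots. Each term is a positive multiple of a product of logarithmic derivatives of those types.
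\end{proof}

Write $M_{Q'|Q}(s)=n_\beta(\sigma,s)R_{Q'|Q}(s)$, where $R_{Q'|Q}$ is the product of the normalized local operators \cite[\S4]{FLM15}. The scalar $n_\beta$ depends only on $\sigma$ and $\beta$, has modulus one on $i\R$, and satisfies $n_{-\beta}(\sigma,-s)=n_\beta(\sigma,s)^{-1}$. We need two known facts.
\begin{enumerate}[label=\textup{(I$_{\arabic*}$)}]
\item For fixed $\sigma$, the integral of $|n_\beta'(\sigma,it)|$ over $|t|\le t_0$ grows at most polynomially in $t_0$ \cite[Theorem~5.3]{Mul02}. No uniformity in $\sigma$ is needed.
\item On the $\bK(N)$-fixed vectors of a $\bK_\infty$-type whose highest weight has norm $O(Y)$,
\[
\int_{t_0}^{t_0+1}\norm{R_{Q'|Q}'(it)}\,dt\ll\log N+Y,
\]
uniformly in $\sigma$ and $t_0$. Under (BD) this follows from \cite[Proposition~5.16]{FLM15}, whose proof is local and is unaffected by translating $t$. Property (BD) holds for every $G$ by \cite[Corollary~1.6]{GLMS26}.
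\end{enumerate}

\begin{proposition}[Independence of the vector]\label{prop:indep}
Let $\sigma$ be regular and let $T\ge C(\log N+Y)$. There is a number $\mathcal W=\mathcal W(\sigma,T,Y)$ with the following property. If $\Lap(\sigma,\kappa)\le Y^2$ and $\phi\in\mathcal A_\sigma$ is a $\bK(N)$-fixed unit vector of type $\kappa$, then
\[
\tfrac12\mathcal W\le\int_{i\fa_M^*}\norm{\Lambda^TE(\phi,\lambda)}^2e^{-|\lambda|/Y}d\lambda\le\tfrac32\mathcal W.
\]
\end{proposition}

\begin{proof}
Apply the formula of Lemma~\ref{lem:MS} in the Levi subgroup generated by $M$ and the root groups of $\pm\beta$, with a fixed truncation parameter. There it has two terms, a constant and a positive multiple of the logarithmic derivative. Since norms are non-negative, every logarithmic derivative satisfies $\mathsf D\ge-C$.

Put $v_\beta=\max(0,-n_\beta'/n_\beta)$, a function of $\langle\lambda,\beta^\vee\rangle$. As a function of $\lambda$ it does not depend on the sign of $\beta$. The highest weight of $\kappa$ has norm $O(Y)$. By the lower bound for $\mathsf D$ and (I$_2$), there is a function $e_\beta\ge0$ of $\langle\lambda,\beta^\vee\rangle$ with integral $O(\log N+Y)$ over every unit interval, such that
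\[
\norm{\mathsf D(\lambda)-v_\beta(\lambda)}\le e_\beta(\lambda)
\]
on the $\bK(N)$-fixed vectors of type $\kappa$, for every $\mathsf D$ of type $\pm\beta$.

Replace each operator in Lemma~\ref{lem:MS} by the corresponding $v_\beta$ and integrate against $e^{-|\lambda|/Y}$. Call the result $\mathcal W$. It is finite by (I$_1$), and
\[
\mathcal W\asymp\sum_{\mathcal B}T^{r_M-|\mathcal B|}\int\prod_{\beta\in\mathcal B}v_\beta\ e^{-|\lambda|/Y}d\lambda,
\]
where $\mathcal B$ runs over all linearly independent sets of types. The error is bounded by a constant times a sum of terms
\[
T^{r_M-|\mathcal B|-|\mathcal B'|}\int\prod_{\beta\in\mathcal B}v_\beta\prod_{\beta\in\mathcal B'}e_\beta\ e^{-|\lambda|/Y}d\lambda,
\]
where $\mathcal B\sqcup\mathcal B'$ is linearly independent and $\mathcal B'\ne\emptyset$. Take the $\langle\lambda,\beta^\vee\rangle$ for these roots among the coordinates. The weight varies by a bounded factor on unit cubes. Integrating first in the coordinates from $\mathcal B'$, we bound the term by $O\bigl(((\log N+Y)/T)^{|\mathcal B'|}\mathcal W\bigr)$. For $C$ large the total error is at most $\mathcal W/2$.
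\end{proof}

\subsection{Comparison of levels}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $N$ be the level of $K$ and $D=\dim\tau$, so that $N\ll D^C$. After increasing $T$ by $O(\log N+Y)$, we may assume that Proposition~\ref{prop:indep} applies at the level $N^C$ of Proposition~\ref{prop:sep}. It suffices to bound $\norm{\Lambda^T\Pi_Y}_{\HS}^2$ on $L^2_{\cont}(\tau)$.

By Langlands' spectral decomposition, $L^2_{\cont}$ is the sum of $\mathcal E_{\res}$ and the wave packets attached to cuspidal representations $\sigma$ of proper Levi subgroups. Suppose that $w\sigma\simeq\sigma$ with $w\ne1$. Choose a cocharacter $\nu_0$ of $A_M$, depending only on $w$, with $\nu=\nu_0-w\nu_0\ne0$. Then $\omega_\sigma\circ\nu=1$. The non-regular $\sigma$ therefore contribute to a fixed finite collection of spaces $\mathcal E_{P,\nu,1}$. Apply Proposition~\ref{prop:fixed} to these spaces and to $\mathcal E_{\res}$, for each constituent of $\tau$. By Corollary~\ref{cor:level}(2), their contribution is $O(Y^CT^rD^{1-\delta})$.

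Now fix $P$, and let $\nu$ be as in Section~\ref{sec:degen}. For a representation $\tau'$ of $\bK_f$ put
\[
\mathcal I_\chi(\tau',Y)=\sum_{\sigma,\kappa}\sum_\phi\int_{\Lap(\sigma,\kappa)+|\lambda|^2\le Y^2}\norm{\Lambda^TE(\phi,\lambda)}^2d\lambda.
\]
Here $\sigma$ is regular with $\omega_\sigma\circ\nu=\chi^{-1}$, and $\phi$ runs over an orthonormal basis of the $\kappa$-isotypic part $\mathcal A_\sigma(\tau')_\kappa$. It remains to bound $\sum_\chi\mathcal I_\chi(\tau,Y)$. For irreducible $\tau'$, Proposition~\ref{prop:fixed} gives
\begin{equation}\label{eq:Ichi}
\mathcal I_\chi(\tau',Y)\ll Y^CT^r(\dim\tau')^{1-\delta}.
\end{equation}

Take $\tau_\chi$ from Proposition~\ref{prop:sep}. After discarding unnecessary constituents, we may assume that it has at most $\dim\tau^U[\chi]$ of them. By Frobenius reciprocity, for the $\sigma$ above, $\dim\mathcal A_\sigma(\tau')_\kappa$ is an additive non-negative function of the $\bK_M$-module $\tau'^{\,U}[\chi]$. Hence
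\[
\dim\mathcal A_\sigma(\tau)_\kappa\le\dim\mathcal A_\sigma(\tau_\chi)_\kappa.
\]
Apply Proposition~\ref{prop:indep} to the coordinates of the vectors in both spaces, and split the integral into the shells $jY\le|\lambda|<(j+1)Y$. This gives
\[
\mathcal I_\chi(\tau,Y)\ll\sum_{j\ge0}e^{-j}\,\mathcal I_\chi(\tau_\chi,(j+2)Y).
\]
Let $\tau'$ run over the constituents of all the $\tau_\chi$, with multiplicity. There are at most $\dim\tau^U$ of them. By \eqref{eq:Ichi} and H\"older's inequality,
\[
\sum_\chi\mathcal I_\chi(\tau,Y)\ll Y^CT^r\sum_{\tau'}(\dim\tau')^{1-\delta}\ll_\epsilon Y^CT^r(N^\epsilon D)^{1-\delta}(\dim\tau^U)^\delta.
\]
By Corollary~\ref{cor:level}, $\dim\tau^U\ll D^{1-c}$. Taking $\epsilon$ small proves the theorem.
\end{proof}

\section{The limit multiplicity theorem}\label{sec:limit}

For irreducible $\tau$, Theorem~\ref{thm:res} and \eqref{eq:cusp} give
\begin{equation}\label{eq:disc}
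\dim\Pi_YL^2_{\disc}(\tau)\ll Y^C\dim\tau.
\end{equation}
Together with \eqref{eq:volumes} and Corollary~\ref{cor:level}, they also give, for $\tau=\Ind_K^{\bK_f}1$ of dimension $D$,
\begin{equation}\label{eq:tail}
\mass_Y\bigl([G]\smallsetminus\Omega_T,L^2_{\disc}(\tau)\bigr)\ll Y^C\bigl(e^{-cT}D+D^{1-\delta}\bigr).
\end{equation}

The following comparison is valid for any reductive group. Let $h$ be a smooth compactly supported function acting on $L^2(\tau)$, and let $\Omega\subset[G]$ be compact, with complement $\Omega^c$. For every $j$, the operator $\Lap^jR(h)\Lap^j$ has norm $O_{h,j}(1)$. Writing $R(h)=\Lap^{-j}(\Lap^jR(h)\Lap^j)\Lap^{-j}$ and taking $j$ large, we obtain
\begin{multline}\label{eq:compare}
\Bigl|\tr R_{\disc}(h)-\int_\Omega\tr\mathcal K_h(x,x)\,dx\Bigr|
=\bigl|\tr(1_{\Omega^c}R_{\disc}(h)1_{\Omega^c})-\tr(1_\Omega R_{\cont}(h)1_\Omega)\bigr|\\
\ll_{h,j}\sum_{Y=2,4,8,\dots}Y^{-4j}\Bigl(\mass_Y(\Omega^c,L^2_{\disc}(\tau))+\mass_Y(\Omega,L^2_{\cont}(\tau))\Bigr).
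\end{multline}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $K$ be the closure of $\Gamma$ in $\bK_f$ and put $\tau=\Ind_K^{\bK_f}1$. By strong approximation, $L^2(\tau)=L^2(\Gamma\backslash G(\R))$ and $D=\dim\tau=[G(\Z):\Gamma]$. Take $\Omega=\Omega_T$ with $T=C\log(2D)$. By Theorem~\ref{thm:cont} and \eqref{eq:tail}, the right side of \eqref{eq:compare} is $O_h(D^{1-\delta})$. For central $z$, the trace of $\tau(z)$ is $D$ if $z\in K$ and zero otherwise. Apply Lemma~\ref{lem:kernel} to the constituents of $\tau$ and use Corollary~\ref{cor:level}(2). The integral in \eqref{eq:compare} is then
\[
D\vol[G]\sum_{z\in Z_G\cap\Gamma}h(z)+O_h(D^{1-\delta}).
\]
This proves the first assertion. By Theorem~\ref{thm:res} and Corollary~\ref{cor:level}(2), the trace of $h$ on $L^2_{\res}(\tau)$ is $O_h(D^{1-\delta})$, which proves the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
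Now $G$ is reductive over $F$. By restriction of scalars we regard it as a group over $\Q$, and we identify $[G]$ with the quotient of $G(\Q)\backslash G(\A)$ by the identity component of the real points of the split center. Fix $h$. Choose a compact open subgroup $K_S$ at the finite places of $S$ under which $h$ is bi-invariant. Put $K_0'=K_SK_0$ and $\tau=\Ind_{K_SK}^{K_0'}1$, so that $L^2([G])^{K_SK}=L^2(\tau)$. We claim that, along the family and uniformly in $Y$,
\begin{align}
\mass_Y(\Omega,L^2_{\cont}(\tau))&\le o(1)\,Y^C\dim\tau,\label{eq:a}\\
\mass_Y(\Omega^c,L^2_{\disc}(\tau))&\le\bigl(\epsilon(\Omega)+o(1)\bigr)Y^C\dim\tau\label{eq:b}
\end{align}
for every compact $K_0'$-invariant set $\Omega$, where $\epsilon(\Omega)\to0$ as $\Omega$ exhausts $[G]$.

\textbf{Step 1}: We pass to a product. Let $\widetilde G=G_0\times G_1\times\dots\times G_m$, where $G_0$ is the connected center and $G_1,\dots,G_m$ are the $\Q$-simple factors of the simply connected cover of the derived group. Choose $\Lap$ compatibly with this decomposition. The group $G(\R)^\circ$ has finitely many orbits on $[G]/K_0'$. By real approximation they have representatives $g_j\in G(\A_f)$. Choose a compact open subgroup $\widetilde K$ of $\widetilde\bK=\prod_i\bK_{i,f}$ whose image lies in every $g_jK_0'g_j^{-1}$. The maps $x\mapsto xg_j$ define a proper surjection
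\[
\bigsqcup_j[\widetilde G]/\widetilde K\longrightarrow[G]/K_0'.
\]
It is equivariant for $\widetilde G(\R)^\circ$ and independent of $K$. The image of the invariant measure is a positive multiple of the invariant measure on each orbit. After rescaling by these constants, pullback is an isometry $L^2(\tau)\to L^2([\widetilde G])(\widetilde\tau)$ commuting with $\Lap$. Here $\widetilde\tau$ is induced to $\widetilde\bK$ from the sum of the pullbacks of $\tau$. By Langlands' spectral decomposition, the discrete spectrum at a fixed level is the closed span of the eigenvectors of $\Lap$. So the isometry respects both the discrete and the continuous parts.

The representation $\widetilde\tau$ is a permutation representation of dimension $O(\dim\tau)$. Let $i\ge1$, and let $H$ be the corresponding $F$-simple normal subgroup of $G$. The group $K_0\cap H(\A_F^S)^+$ is normal in $K_0$. Its orbits on $K_0/K$ have a common size, which tends to infinity by non-degeneracy. The image of $\widetilde K\cap G_i(\A_f)$ under each pullback has finite index in this group. Hence all orbits of all the groups $\bK_{i,f}$, $i\ge1$, in $\widetilde\tau$ have size at least $D_0$, where $D_0\to\infty$.

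\textbf{Step 2}: We prove \eqref{eq:a} and \eqref{eq:b} for $\widetilde G$ and $\widetilde\tau$. Decompose $\widetilde\tau$ into irreducible representations $\bigotimes\tau_i$. The projection $\Pi_Y$ is dominated by the tensor product of the corresponding projections for the factors. If $[G_i]$ is compact, it has no continuous spectrum and $\dim\Pi_YL^2(\tau_i)\ll Y^C\dim\tau_i$, by the kernel of $f_Y*f_Y$. Let $\widetilde\Omega_T$ be the product of these compact quotients and the sets $\Omega_T$ for the other factors.

On the continuous spectrum of the product, at least one factor is continuous. Fix its index $i$ and bound each other factor by \eqref{eq:trivial}, which contributes $O_T(Y^C\dim\tau_j)$. The sum over the constituents is then $O_T(Y^C)$ times $\mass_Y(\Omega_T,L^2_{\cont}(\widetilde\tau|_{\bK_{i,f}}))$, computed for $G_i$. Applying Theorem~\ref{thm:cont} to each orbit gives
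\[
\mass_Y(\widetilde\Omega_T,L^2_{\cont}(\widetilde\tau))\ll_TY^CD_0^{-\delta}\dim\widetilde\tau.
\]
A point outside $\widetilde\Omega_T$ has at least one coordinate outside $\Omega_T$. Use \eqref{eq:tail} for that factor and \eqref{eq:disc} for the others. This gives
\[
\mass_Y(\widetilde\Omega_T^c,L^2_{\disc}(\widetilde\tau))\ll Y^C(e^{-cT}+D_0^{-\delta})\dim\widetilde\tau.
\]
Since the map in Step~1 is proper, \eqref{eq:a} and \eqref{eq:b} follow.

\textbf{Step 3}: We evaluate the kernel on a fixed $\Omega$. We have
\[
\vol(K)\int_\Omega\tr\mathcal K_h(x,x)\,dx=\int_\Omega\sum_{\gamma\in G(F)}(h\otimes1_K)(x^{-1}\gamma x)\,dx.
\]
On a compact lift of $\Omega$ only finitely many $\gamma$ contribute, independently of $K$. For non-central $\gamma$ and fixed $x$, the measure of the set of $k\in K_0$ with $k^{-1}(x^{-1}\gamma x)^Sk\in K$ tends to zero along a non-degenerate family. This is the conjugacy class estimate of \cite[\S5]{FL18a}, as used in \cite[\S3]{FL18b}. By dominated convergence, the integral is $\vol(\Omega)\sum_{z\in Z_G(F)\cap K}h(z)+o(1)$.

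Multiply \eqref{eq:compare} by $\vol(K)=\vol(K_0)/\dim\tau$ and apply \eqref{eq:a} and \eqref{eq:b}. We find
\[
\limsup\Bigl|\mu_K(\hat h)-\sum_{z\in Z_G(F)\cap K}h(z)\Bigr|\ll_h\epsilon(\Omega)+\vol(\Omega^c).
\]
Letting $\Omega$ exhaust $[G]$ completes the proof.
\end{proof}

\begin{remark}[Scope of the argument]
The proof bounds the continuous spectrum on average over the inducing data. It does not prove (TWN), which concerns each datum separately. As in \cite{FL18b,GLMS26}, the subgroups $K$ lie in a fixed compact open subgroup and the number field is fixed. We have not made the exponent $\delta$ explicit.
\end{remark}

\end{document}
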